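\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\E}{\mathsf{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Bin}{Bin}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\e}{\varepsilon}
\newcommand{\tran}{\mathsf{T}}

\begin{document}

\title[Random tensors of every degree]{The rank of random tensors of every degree,
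and the threshold degree of almost every Boolean function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the rank of a matrix whose columns are random symmetric sign tensors, with no
restriction on the degree. Each column lists the $p=\binom{n}{\le d}$ monomials of degree
at most $d$ at a point of $\{-1,1\}^n$. For every $d=d(n)$, with high probability,
$(1-o(1))p$ distinct random columns are linearly independent over the reals, and
$(1+o(1))p$ of them span $\R^p$. For $d$ near $n/2$ we locate this transition up to a
relative error $O(1/\sqrt{n\log n})$. It follows that almost every Boolean function of $n$
variables has threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$, as conjectured
in 1991 by Aspnes, Beigel, Furst and Rudich and by Wang and Williams. We also obtain the
logarithmic asymptotics of the number of polynomial threshold functions in all degrees.
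The proofs use a recursion for the Fourier coefficients of a random linear dependency,
and sharp threshold theorems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random tensors and the Marchenko-Pastur law}
Let $X$ be a $p\times m$ matrix with independent columns, each consisting of the
square-free monomials of degree $d$ in $n$ independent standardized random variables with
bounded fourth moments. Bryson, Vershynin and Zhao \cite{BVZ} showed that the spectrum of
$\frac1m XX^\tran$ obeys the Marchenko-Pastur law \cite{MP} when $d=o(n^{1/3})$. Yaskov
extended the range to $d=o(n^{1/2})$ in \cite{Y1}, and for random signs to
$\min(d,n-d)=o(n)$ in \cite{Y2}. Xie \cite{Xie} identified the limit for
$d\asymp n^{1/2}$.

A limit law of this kind determines the rank of $X$ up to an error $o(p)$. The problems
on polynomial threshold functions that led Baldi and Vershynin \cite{BV} to random
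tensors require more. They need the rank exactly, and they involve degrees as large as
$n/2$. For variables with a density the rank is maximal almost surely, so the question is
about discrete variables. We study it for signs.

\begin{definition}[Random sign tensors]\label{def: model}
Let $Q=\{-1,1\}^n$ and $1\le d\le n$. Put
$$
N=2^n,\qquad p=\binom{n}{\le d}=\sum_{j=0}^d\binom nj,\qquad R=R(n,d)=\frac pN .
$$
The \emph{tensor} of a point $x\in Q$ is the vector $\x\in\R^p$ with coordinates
$x_I=\prod_{i\in I}x_i$, where $I\subset[n]$ and $|I|\le d$. The \emph{random tensor
matrix} $X$ is the $p\times m$ matrix whose columns are the tensors of a uniformly random
$m$-element subset of $Q$. We write $A_\theta$ for the random subset of $Q$ that contains
each point independently with probability $\theta$.
\end{definition}

Thus $\x$ lists the distinct entries of $(1,x)^{\otimes d}$. This is the model of
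\cite{BV}; the model of \cite{BVZ} retains the coordinates with $|I|=d$. We sample
without replacement because $m$ will be allowed to exceed $\sqrt N$.

\subsection{From the spectrum to the exact rank}
The known results on the rank come mostly from coding theory, since in $0/1$ coordinates
the tensors reduce modulo $2$ to the columns of a generator matrix of a Reed-Muller code.
Abbe, Shpilka and Wigderson \cite{ASW} proved that $(1-\e)p$ random tensors are
independent when $d=o(\sqrt{n/\log n})$, and that $(1+\e)p$ of them span when $d=o(n)$.
Both statements were extended to $d\le cn$, for a small constant $c$: spanning by Sberlo
and Shpilka \cite{SS}, and independence by Bhandari, Harsha, Saptharishi and Srinivasan
\cite{BHSS}. Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{K+}
proved both for $d=n/2+O(\sqrt n)$. To our knowledge, the degrees $d=\alpha n$ with
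$c<\alpha<1/2$ have remained open, even over the reals. For non-symmetric tensors,
Vershynin \cite{V} proved a quantitative form of independence when
$d=o(\sqrt{n/\log n})$.

The \emph{threshold degree} of a function $f:Q\to\{-1,1\}$ is the least degree of a real
polynomial $g$ with $f(x)g(x)>0$ for all $x\in Q$. Let $T(n,d)$ be the number of
functions of threshold degree at most $d$. Zuev \cite{Zuev} proved that
$\log_2T(n,1)\sim n^2$. Baldi and Vershynin \cite{BV} proved that $\log_2T(n,d)\sim np$
for $d=o(\log n)$, and asked what happens in high degrees.

Aspnes, Beigel, Furst and Rudich \cite{ABFR}, and independently Wang and Williams
\cite{WW}, conjectured that almost every function has threshold degree
$\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. The lower bound follows from a count of
regions, as Anthony \cite{Anthony} and Alon (see \cite{Saks}) observed. The best upper
bound we know of is $n/2+O(\sqrt{n\log n})$, due to O'Donnell and Servedio \cite{OS}.

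\subsection{New results}
Our first result determines the rank in every degree.

\begin{theorem}[Rank of random tensors]\label{thm: rank}
Fix $\e>0$. Let $1\le d\le n$ and $m\le N$ depend on $n$ in any way such that
$|m-p|\ge\e p$. Then the random tensor matrix satisfies
$$
\Prob\big\{\rank X=\min(m,p)\big\}\to1\qquad\text{as }n\to\infty .
$$
\end{theorem}

Near $d=n/2$, raising the degree by one changes $R$ by an amount of order $n^{-1/2}$.
The next result locates the transition on a finer scale than that.

\begin{theorem}[The middle degrees]\label{thm: middle}
There is an absolute constant $C$ such that the following holds for all large $n$ and
all $d$ with $|d-(n-1)/2|\le\sqrt n$. With probability at least $1-e^{-\sqrt n}$, the
tensors of the points of $A_\theta$ are linearly independent if
$\theta\le R-C/\sqrt{n\log n}$, and they span $\R^p$ if $\theta\ge R+C/\sqrt{n\log n}$.
\end{theorem}

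This precision is enough to prove the conjecture.

\begin{theorem}[Threshold degree of almost every function]\label{thm: degree}
For all large $n$, all but a fraction $3e^{-\sqrt n}$ of the functions
$f:Q\to\{-1,1\}$ have threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.
\end{theorem}

\begin{theorem}[Threshold functions of every degree]\label{thm: count}
Let $1\le d\le n$ depend on $n$ in any way, and let $n\to\infty$.
\begin{enumerate}[\quad(a)]
\item We have $\log T(n,d)=(1+o(1))\log\binom{N}{\le p}$.
\item Fix $\e>0$. Give independent uniform $\pm1$ labels to a uniformly random
$m$-element subset of $Q$. The probability that some polynomial of degree at most $d$ has
these signs tends to $1$ if $m\le(2-\e)p$, and to $0$ if $m\ge(2+\e)p$.
\end{enumerate}
\end{theorem}

\begin{remark}
By part (a), the formula $\log_2T(n,d)\sim np$ of \cite{BV} holds exactly when $d=o(n)$.
If $d/n\to\alpha<1/2$, then $\log_2T(n,d)\sim(1-H(\alpha))np$, where $H$ is the binary
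entropy. Part (b) gives Cover's capacity of two patterns per coefficient \cite{Cover},
although the tensors are not in general position.
\end{remark}

\subsection{Threshold functions via linear independence}
The \emph{rank} of a set $A\subset Q$ is the rank of its tensors. Put
$$
\nul A=|A|-\rank A,\qquad \corank A=p-\rank A .
$$
The set is \emph{independent} if $\nul A=0$ and \emph{spanning} if $\corank A=0$. The
corank is the dimension of the space of multilinear polynomials of degree at most $d$
that vanish on $A$. The \emph{closure} $\cl A$ consists of the points whose tensors lie in
the span of the tensors of $A$. A set equal to its closure is a \emph{flat}. We add the
degree as a subscript when it varies.

Identify $Q$ with $\F_2^n$ through the bits $(1-x_i)/2$, and let $\bar\x\in\F_2^p$ list
the monomials of degree at most $d$ in these bits. Using $\bar\x$ in place of $\x$ gives
the \emph{binary} versions of all these notions. Over $\R$, the monomials in the bits and
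in the signs span the same space. Since an odd minor is nonzero,
\begin{equation}\label{eq: fields}
\text{the real rank of a set is at least its binary rank.}
\end{equation}
The orthogonal complement of the polynomials of degree at most $d$ consists of the
polynomials of degree at most $n-d-1$, multiplied by $x_1\cdots x_n$ in the real case.
Hence, over either field,
\begin{equation}\label{eq: duality}
\corank_d A=\nul_{n-d-1}(Q\setminus A).
\end{equation}

The sign patterns that polynomials of degree at most $d$ take on a set $B\subset Q$
correspond to the regions cut out of $\R^p$ by the hyperplanes $\x^\perp$, $x\in B$. We
use three classical facts about hyperplane arrangements, stated in this setting.

\begin{theorem}[Counting regions \cite{Winder,Zas,Cover}]\label{thm: regions}
For nonempty $B\subset Q$, the number of these regions equals
\begin{equation}\label{eq: Winder}
\sum_{A\subset B}(-1)^{\nul A}.
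\end{equation}
It is at most $2\binom{|B|-1}{\le p-1}\le\binom{|B|}{\le p}$. For $B=Q$, it is at least
the number of flats.
\end{theorem}

Formula \eqref{eq: Winder} is due to Winder. We read it as an expectation over a
uniformly random subset of $B$. This gives
\begin{equation}\label{eq: reduction}
\Prob\{\text{random labels on }B\text{ are realized in degree }d\}
\ge1-2\,\Prob\{B\cap A_{1/2}\text{ is dependent}\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm: degree}]
By symmetry of the binomial coefficients and Stirling's formula, there is an absolute
constant $c>0$ with
$$
R(n,\lceil n/2\rceil)\ge\frac12+\frac c{\sqrt n},\qquad
R(n,\lfloor n/2\rfloor-1)\le\frac12-\frac c{\sqrt n}.
$$
For large $n$ we have $c/\sqrt n>C/\sqrt{n\log n}$. So Theorem~\ref{thm: middle} applies
with $d=\lceil n/2\rceil$ and $\theta=1/2$. By \eqref{eq: reduction} with $B=Q$, a random
function has threshold degree above $\lceil n/2\rceil$ with probability at most
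$2e^{-\sqrt n}$. For $d=\lfloor n/2\rfloor-1$, Theorem~\ref{thm: regions} and Hoeffding's
inequality give $2^{-N}T(n,d)\le\exp(-2c^2N/n)\le e^{-\sqrt n}$.
\end{proof}

\subsection{Linear independence: new estimates}
The other main results follow from the three statements below. From now on
$\e\in(0,1/10)$ is fixed, $n$ is large in terms of $\e$, and $\log$ is the natural
logarithm.

\begin{theorem}[Independence in high degrees]\label{thm: high}
If $n^{1/4}\le d\le n/2$, then $A_{(1-\e)R}$ is dependent over $\R$ with probability at
most $N^{-2}$.
\end{theorem}

\begin{theorem}[Independence in low degrees]\label{thm: low}
Let $1\le d\le n^{1/4}$ and $m\le(1-\e)p$. The binary closure of $m$ points drawn
independently and uniformly from $Q$ has expected size at most $3m+2^{-\e p/2}N$.
\end{theorem}

\begin{theorem}[Spanning]\label{thm: span}
If $1\le d\le n/2$ and $m\ge(1+4\e)p$, then a uniformly random $m$-element set is
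spanning over $\R$ with probability $1-o(1)$.
\end{theorem}

Section~\ref{s: middle} proves Theorem~\ref{thm: middle}, as well as
Theorem~\ref{thm: high} for $d$ within $n/\log^2n$ of $n/2$. Section~\ref{s: Fourier}
proves the rest of Theorem~\ref{thm: high}. Theorems~\ref{thm: low} and~\ref{thm: span}
are proved in Sections~\ref{s: low} and~\ref{s: span}.

\begin{proof}[Proof of Theorem~\ref{thm: rank}]
Let $d\le n/2$ and $m=\lfloor(1-2\e)p\rfloor$. The set $A_{(1-\e)R}$ has more than $m$
points with probability at least $1/2$. So for $d\ge n^{1/4}$, Theorem~\ref{thm: high}
gives
\begin{equation}\label{eq: m+1}
\Prob\{\text{a uniformly random $(m+1)$-element set is dependent}\}\le2N^{-2}.
\end{equation}
For $d\le n^{1/4}$ we have $p=2^{o(n)}$. Draw $m$ uniform points one at a time. By
Theorem~\ref{thm: low}, some point falls in the binary closure of its predecessors with
probability at most $m(3m/N+2^{-\e p/2})=o(1)$. Otherwise the points are distinct, and
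they are independent by \eqref{eq: fields}. Since $\e$ is arbitrary, this proves the
theorem for $d\le n/2$ and $m<p$. Theorem~\ref{thm: span} covers $m>p$.

For $n/2<d\le n-2$, pass to complements using \eqref{eq: duality}. The dimension in
degree $n-d-1$ is $N-p\le p$, so the hypothesis is preserved. For $d\ge n-1$, every proper
subset of $Q$ is independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: count}]
(a) The upper bound is part of Theorem~\ref{thm: regions}, and the case $d=1$ is Zuev's
theorem. For $2\le d\le n/2$ we count flats, as in \cite{Zuev,BV}. Let
$m=\lfloor(1-2\e)p\rfloor$.

If $d\ge n^{1/4}$, then by \eqref{eq: m+1} a random $m$-element set $A$ has
$\E|\cl A\setminus A|\le2/N$. Hence at least half of these sets are flats. If
$d\le n^{1/4}$, then $p\ge n^2/2$, so the bound in Theorem~\ref{thm: low} is at most $4m$.
Hence at least half of the $m$-element sets are binary independent and have at most $10m$
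points in their binary closure. By \eqref{eq: fields}, the real closure of a binary
independent set lies in its binary closure. So there are at least $2^{-10m-1}\binom Nm$
flats, and in this range $m=o(\log\binom Nm)$. In both cases
$$
\log T(n,d)\ge(1-o(1))\log\binom Nm .
$$
Put $p_*=\min(p,N/2)=(1-o(1))p$. Concavity of $j\mapsto\log\binom Nj$ gives
$\log\binom Nm\ge\frac m{p_*}\log\binom N{p_*}$. Moreover
$\binom N{\le p}\le(N+1)\binom N{p_*}$, and $\log(N+1)=o(\log\binom N{p_*})$. Letting
$\e\to0$ proves (a) for $d\le n/2$. In particular
$\log_2T(n,\lfloor n/2\rfloor)\sim N$, which settles the larger degrees by monotonicity.

(b) Let $B$ be the labeled set. Given its size, $B\cap A_{1/2}$ is uniformly distributed.
If $m\le(2-\e)p$, this size is at most $(1-\e/4)p$ with probability $1-o(1)$. The first
claim now follows from Theorem~\ref{thm: rank} and \eqref{eq: reduction}. If
$m\ge(2+\e)p$, the probability in question is at most $2^{-m}\binom m{\le p}=o(1)$.
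\end{proof}

\subsection{Optimality}
The location $m=p$ of the transition is forced by the dimension. For even $n$,
Theorem~\ref{thm: degree} gives a single value. For odd $n$ the value $\lceil n/2\rceil$
cannot be omitted, since Theorem~\ref{thm: regions} gives $T(n,(n-1)/2)\le2^{N-1}$.

Two refinements are not proved here. First, Wang and Williams also predicted that for
odd $n$ each of the two values occurs with probability tending to $1/2$. By
\eqref{eq: Winder}, this would follow if $X$ had full rank with high probability outside
a window $|m-p|=o(\sqrt N)$. Our window is much wider. Second, the argument of
Section~\ref{s: Fourier} uses Euclidean geometry, so it does not give
Theorem~\ref{thm: rank} over $\F_2$ in all degrees. Theorem~\ref{thm: middle} does hold
over $\F_2$, and we prove it in that form.

\section{Degrees near \texorpdfstring{$n/2$}{n/2}: Proof of Theorem~\ref{thm: middle}}
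\label{s: middle}

In this section ranks and closures are binary unless we say otherwise. By
\eqref{eq: fields}, this suffices.

\subsection{A deterministic bound on the rank}
We use the following consequence of Wei's computation of the generalized Hamming weights
of Reed-Muller codes.

\begin{lemma}[Wei \cite{Wei}; see also \cite{BHL,ASW}]\label{lem: Wei}
Let $0\le s\le n$ and $d\ge0$ be integers. Every set of at least $2^s$ points of $\F_2^n$
has rank at least $\binom s{\le d}$ in degree $d$.
\end{lemma}

Enlarging a set cannot decrease its nullity. Therefore
\begin{equation}\label{eq: small nullity}
|K|\le2^s\quad\Longrightarrow\quad\nul K\le2^s-\binom s{\le d}.
\end{equation}
Apply this to $K=Q\setminus\cl A$ in degree $n-d-1$ and use \eqref{eq: duality}. We get
\begin{equation}\label{eq: small corank}
|Q\setminus\cl A|\le2^{n-l}\quad\Longrightarrow\quad
\corank A\le p_l:=\binom{n-l}{\le d-l},
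\end{equation}
where $p_l=0$ for $l>d$. By \eqref{eq: fields}, the lemma and both implications hold over
$\R$ as well.

\subsection{The closure probability}
For $d<n$, let
$$
h(\theta)=h_{n,d}(\theta)=\Prob\big\{0\in\cl(A_\theta\setminus\{0\})\big\}.
$$
Invertible affine maps of $\F_2^n$ preserve the degree of a polynomial. So the origin can
be replaced here by any other point, and the event is invariant under $GL_n(\F_2)$.
Russo's formula gives $\frac{d}{d\theta}\E\rank A_\theta=N(1-h(\theta))$, whence
\begin{equation}\label{eq: area}
\int_0^1(1-h(\theta))\,d\theta=R .
\end{equation}
The idea of combining this identity with sharp threshold theorems is due to Kudekar et al.\
\cite{K+}. We need the following two.

\begin{theorem}[Talagrand \cite{Tal}; Bourgain and Kalai \cite{BK}]\label{thm: sharp}
There is an absolute constant $c_0\in(0,1)$ such that the following holds for large $n$.
Consider a nontrivial increasing family of subsets of $\F_2^n\setminus\{0\}$ that is
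invariant under $GL_n(\F_2)$. Let $h(\theta)$ be the probability that it contains
$A_\theta\setminus\{0\}$. Then
\begin{align}
\frac d{d\theta}\log\frac h{1-h}&\ge\frac{c_0n}{\theta\log(2/\theta)}
&&\text{for }0<\theta<1,\label{eq: Talagrand}\\
\frac d{d\theta}\log\frac h{1-h}&\ge c_0\,n\log n
&&\text{for }0.001\le\theta\le0.999.\label{eq: BK}
\end{align}
\end{theorem}

Inequality \eqref{eq: Talagrand} uses only transitivity of the action. Inequality
\eqref{eq: BK} is the case of the general linear group in \cite{BK}. It is stated in this
form, for our function $h$, in the analysis of block decoding in \cite{K+}.

\begin{lemma}\label{lem: location}
Let $\kappa=c_0n/\log(8/R)$, and assume that $\kappa\ge2$. Then
$$
h\big((1-1/\kappa)R\big)\le\frac12 .
$$
If $(1+\e)^2R<1$, then also $1-h\big((1+\e)^2R\big)\le\e^{-1}(1+\e)^{-\kappa}$.
\end{lemma}

\begin{proof}
By \eqref{eq: Talagrand}, the function $\theta^{-\kappa}h/(1-h)$ is nondecreasing on
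$[R/4,1)$. Let $\theta_0=(1-1/\kappa)R$. If $h(\theta_0)>1/2$, then
$1-h(\theta)<(\theta_0/\theta)^\kappa$ for $\theta\ge\theta_0$. Then \eqref{eq: area}
gives $R<\theta_0+\theta_0/(\kappa-1)=R$, a contradiction.

Since $h$ is increasing, \eqref{eq: area} also gives $\theta(1-h(\theta))\le R$. Hence
$h/(1-h)\ge\e$ at $\theta=(1+\e)R$. Multiplying $\theta$ by $1+\e$ multiplies this ratio by
at least $(1+\e)^\kappa$.
\end{proof}

For $d\le n/2$ write $\gamma=1/2-d/n$. Lemma~\ref{lem: rate} in the appendix gives an
absolute constant $c>0$ with
\begin{equation}\label{eq: kappa}
\kappa\ge c\min\big(\gamma^{-2},\,n/\log n\big).
\end{equation}

\subsection{Removing the last dependencies}
A small value of $h$ means that few points take part in dependencies. We now show that a
slight thinning destroys all of them. Generalized Hamming weights were used for a step of
this kind by Pfister, Sprumont and Z\'emor \cite{PSZ}.

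\begin{proof}[Proof of Theorem~\ref{thm: middle}]
The range of $d$ is invariant under $d\mapsto n-d-1$. By \eqref{eq: duality}, it is enough
to prove independence. The central limit theorem gives $0.01\le R\le0.99$, so $\kappa$ is
of order $n$. Put
$$
l=\big\lceil3\sqrt{n\log n}\,\big\rceil,\qquad
\theta_1=\Big(1-\frac1\kappa\Big)R-\frac{2l}{c_0n\log n}.
$$
Lemma~\ref{lem: location} and \eqref{eq: BK} give $h(\theta_1)\le e^{-2l}$.

For a set $B$, let $K(B)$ consist of the points $x\in B$ with
$x\in\cl(B\setminus\{x\})$. This is the union of the supports of all dependencies in $B$.
So $\nul B=\nul K(B)$, and $K(B)$ grows with $B$. Since
$\E|K(A_{\theta_1})|=\theta_1Nh(\theta_1)$, Markov's inequality shows that
\begin{equation}\label{eq: core}
|K(A_{\theta_1})|\le2^{n-l}
\end{equation}
with probability at least $1-e^{-l}$. Fix a realization $A$ of $A_{\theta_1}$ that
satisfies \eqref{eq: core}.

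Let $B\subset A$ be dependent, and choose $s$ with $2^{s-1}<|K(B)|\le2^s$. Then
$s\le n-l$, and \eqref{eq: small nullity} gives
$$
\nul B\le2^s\,\Prob\{\Bin(s,\tfrac12)>d\}
\le2|K(B)|\;\Prob\{\Bin(n-l,\tfrac12)>d\}.
$$
We have $d-(n-l)/2\ge1.4\sqrt{n\log n}$. By Hoeffding's inequality the last probability is
at most $n^{-3.9}$. Thus
\begin{equation}\label{eq: ratio}
|K(B)|\ge n^3\nul B\qquad\text{for every }B\subset A .
\end{equation}

Let $B_t$ retain each point of $A$ independently with probability $t$, and put
$\nu(t)=\E\nul B_t$. By Russo's formula and \eqref{eq: ratio},
$$
t\nu'(t)=t\sum_{x\in A}\Prob\{x\in\cl(B_t\setminus\{x\})\}=\E|K(B_t)|\ge n^3\nu(t).
$$
So $t^{-n^3}\nu(t)$ is nondecreasing, and $\nu(1-1/n)\le Ne^{-n^2}$. We conclude that
$A_{(1-1/n)\theta_1}$ is dependent with probability at most
$e^{-l}+Ne^{-n^2}\le e^{-\sqrt n}$. Finally,
$(1-1/n)\theta_1\ge R-C/\sqrt{n\log n}$ for a suitable absolute constant $C$.
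\end{proof}

\subsection{Amplification on subspaces}
Farther from $n/2$ we use a different way to make $h$ small. Abbe and Sandon \cite{AS}
boost decoding probabilities by restricting to many subspaces. The next lemma is a variant
of their idea.

\begin{lemma}\label{lem: amplification}
For $0\le l\le d<n$, we have $h_{n,d}(\theta)\le h_{n-l,d-l}(\theta)^{2^l}$.
\end{lemma}

\begin{proof}
For a linear subspace $U$ of codimension $l$, let $E_U$ be the event that $0$ lies in the
closure of $(A_\theta\cap U)\setminus\{0\}$ in degree $d-l$. Its probability is
$h_{n-l,d-l}(\theta)$. If $E_U$ fails, some polynomial of degree at most $d-l$ equals $1$
at the origin and vanishes on $(A_\theta\cap U)\setminus\{0\}$. Multiply it by the
indicator of $U$, which has degree $l$. The product shows that
$0\notin\cl_d(A_\theta\setminus\{0\})$. Hence $h_{n,d}(\theta)\le\Prob(\bigcap_UE_U)$.

Let $M$ be the number of such subspaces. Each nonzero point belongs to at most $2^{-l}M$
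of them. Finner's inequality \cite{Finner} states that if each of a family of independent
variables influences at most $r$ of the events $E_U$, then
$\Prob(\bigcap_UE_U)\le\prod_U\Prob(E_U)^{1/r}$. Take $r=2^{-l}M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: high} for $\gamma\le1/\log^2n$]
Take $l=\lceil2\log_2n\rceil$. By Lemma~\ref{lem: stability},
$R(n-l,d-l)=(1-o(1))R$. By \eqref{eq: kappa}, the parameter $\kappa$ of the pair
$(n-l,d-l)$ tends to infinity. So Lemma~\ref{lem: location} gives
$h_{n-l,d-l}((1-\e)R)\le1/2$, and Lemma~\ref{lem: amplification} gives
$h_{n,d}((1-\e)R)\le2^{-n^2}$. By a union bound over the points, a dependency exists with
probability at most $N2^{-n^2}\le N^{-2}$.
\end{proof}

\section{Intermediate degrees: Proof of Theorem~\ref{thm: high}}\label{s: Fourier}

We now work over $\R$ and assume that
$$
n^{1/4}\le d\le\frac n2-\frac n{\log^2n}.
$$
We regard a linear dependency in $A_\theta$ as a function of the random set and expand it
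in Fourier characters. A weighted norm of its coefficients must grow geometrically from
one level to the next, up to a tiny error. By Parseval's identity, the lowest level is
then tiny too. Estimates that proceed level by level in such an expansion appear in the
Fock space approach to matrix concentration \cite{BKM,BKNPW}. The difficulty here is that
nearby points have strongly correlated tensors, and the weights are designed to handle
this.

\subsection{Parameters}
Put $v_x=\x/\sqrt p$. These are unit vectors, and orthogonality of the monomials gives
$\sum_{x\in Q}v_xv_x^\tran=R^{-1}I$. Hence, for all real $c_x$,
\begin{equation}\label{eq: frame}
\Big\|\sum_{x\in Q}c_xv_x\Big\|^2\le\frac1R\sum_{x\in Q}c_x^2 .
\end{equation}
We use the parameters
$$
q=n^2,\quad k=\lceil6\log^4n\rceil,\quad L=n^{4/5},\quad
\lambda=n^{-2k},\quad \tau=\exp(-n/\log^4n).
$$
Then $2k\le d$ and $\tau^k\le e^{-6n}$. By Lemma~\ref{lem: rate}, $R\le\tau^2$.

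\subsection{Gram matrices of small sets}
If $x,y\in Q$ are at Hamming distance $t$, put $\rho(x,y)=\min(t,n-t)$. This is the
distance from $x$ to $\{y,-y\}$, so it satisfies the triangle inequality.

\begin{lemma}\label{lem: far}
If $\rho(x,y)>L$, then $|\langle v_x,v_y\rangle|\le\lambda/(qn)$.
\end{lemma}

\begin{proof}
The number $\langle\x,\y\rangle$ is the sum of the coefficients of $z^0,\dots,z^d$ in
$(1-z)^t(1+z)^{n-t}$. Let $s=\rho(x,y)$, $\alpha=d/n$ and $r=\alpha/(1-\alpha)\le1$. On the
circle $|z|=r$, this polynomial has modulus at most
$$
(1+r^2)^s(1+r)^{n-2s}=(1+r)^n\big(1-2\alpha(1-\alpha)\big)^s\le(1+r)^ne^{-\alpha s}.
$$
By Lemma~\ref{lem: rate}, $r^{-d}(1+r)^n\le(n+1)p$. Cauchy's estimate now gives
$|\langle v_x,v_y\rangle|\le(n+1)^2e^{-\alpha s}$. Here $\alpha s\ge n^{1/20}$, whereas
$\log(qn/\lambda)=O(\log^5n)$.
\end{proof}

\begin{lemma}\label{lem: few}
The Gram matrix of the vectors $v_x$ of at most $2k$ distinct points has least eigenvalue
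at least $\lambda$.
\end{lemma}

\begin{proof}
Fix one of the points, $x$. Choose a set $J$ of $j\le2k-1$ coordinates such that each of
the other points differs from $x$ somewhere on $J$. The polynomial
$$
f(y)=\prod_{i\in J}\frac{1+x_iy_i}2\cdot\frac1{p_j}
\sum_{I\subset[n]\setminus J,\ |I|\le d-j}x_Iy_I
$$
has degree at most $d$, equals $1$ at $x$, and vanishes at the other points. Its
coefficient vector has squared norm $2^{-j}/p_j$. So the squared distance from $v_x$ to
the span of the other vectors is at least $2^jp_j/p$, which is at least $n^{-j}$ by
Lemma~\ref{lem: decay}. The reciprocals of these squared distances are the diagonal
entries of the inverse Gram matrix. Its trace is therefore at most
$2kn^{2k-1}\le1/\lambda$.
\end{proof}

Call $x\in S$ \emph{isolated in $S$} if $\rho(x,y)>2L$ for all other $y\in S$, and
\emph{crowded in $S$} otherwise. Let $e(S)$ be the least number of points that must be
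removed from $S$ to leave a set with no crowded points. For $x\notin S$,
\begin{equation}\label{eq: e}
e(S)\le e(S\cup\{x\})\le e(S)+1,
\end{equation}
and the first inequality is an equality if $x$ is isolated in $S\cup\{x\}$.

\begin{lemma}\label{lem: Gram}
If $|S|\le q$ and $e(S)\le k$, then for all real $c_x$,
$$
\Big\|\sum_{x\in S}c_xv_x\Big\|^2\ge\Big(1-\frac1n\Big)
\Big(\sum_{x\text{ isolated}}c_x^2+\lambda\sum_{x\text{ crowded}}c_x^2\Big).
$$
\end{lemma}

\begin{proof}
Write $S=S_0\sqcup S_1$, where $|S_1|\le k$ and distinct points of $S_0$ have $\rho>2L$.
Let $S'$ be the set of points of $S$ within $\rho$-distance $L$ of another point of $S$. By
the triangle inequality, a point of $S_1$ is within distance $L$ of at most one point of
$S_0$. Hence $|S'|\le2k$. All points of $S'$ are crowded.

In the Gram matrix of $S$, erase the off-diagonal entries outside $S'\times S'$. By
Lemma~\ref{lem: far}, this changes the matrix by at most $\lambda/n$ in operator norm.
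What remains is the direct sum of an identity matrix and the Gram matrix of $S'$. Apply
Lemma~\ref{lem: few} to the latter.
\end{proof}

\subsection{The Fourier coefficients of a dependency}
Let $\theta=(1-\e)R$, $A=A_\theta$ and $\sigma=\theta/(1-\theta)$. The functions
$$
\chi_S=\prod_{x\in S}\frac{\mathbf 1_{\{x\in A\}}-\theta}{\sqrt{\theta(1-\theta)}},
\qquad S\subset Q,
$$
form an orthonormal basis for functions of $A$. Let $\Pi$ be the orthogonal projection of
$\R^Q$ onto the space of dependencies in $A$. These are the vectors $u$ supported on $A$
with $\sum_xu_xv_x=0$. Fix $y\in Q$, let $u$ be the column of $\Pi$ indexed by $y$, and put
$$
\hat u(S)=\E[\chi_Su]\in\R^Q .
$$
Since $\|u\|\le1$, Parseval's identity gives
\begin{equation}\label{eq: Parseval}
\sum_S\|\hat u(S)\|^2\le1 .
\end{equation}

The coordinate $u_x$ vanishes unless $x\in A$, and on that event
$\chi_{\{x\}}=\sigma^{-1/2}$. Therefore
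\begin{equation}\label{eq: shift}
\hat u_x(S)=\sqrt\sigma\;\hat u_x(S\cup\{x\})\qquad\text{for }x\notin S .
\end{equation}
By linearity, $\sum_x\hat u_x(S)v_x=0$ for every $S$. Together these facts give
\begin{equation}\label{eq: g}
g(S):=\sum_{x\in S}\hat u_x(S)v_x=-\sqrt\sigma\sum_{x\notin S}\hat u_x(S\cup\{x\})v_x .
\end{equation}

Let $|S|\le q$. Split the last sum according to whether $x$ is isolated or crowded in
$S\cup\{x\}$. For the isolated points use \eqref{eq: frame}. There are at most
$2q(n+1)^{2L}$ crowded ones, and for those use the Cauchy-Schwarz inequality. Combining the
two parts by $(a+b)^2\le(1+\e/4)a^2+(1+4/\e)b^2$, we obtain
\begin{equation}\label{eq: one step}
\|g(S)\|^2\le\beta\sum_{\substack{x\notin S\\ \text{isolated}}}\hat u_x(S\cup\{x\})^2
+\delta\sum_{\substack{x\notin S\\ \text{crowded}}}\hat u_x(S\cup\{x\})^2 ,
\end{equation}
where $\beta=(1+\e/4)\sigma/R$ and $\delta=(1+4/\e)\,\sigma\cdot2q(n+1)^{2L}$. We have
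$\sigma/R\to1-\e$ and $\delta\le\tau^2\exp(O(n^{4/5}\log n))$. So for large $n$,
\begin{equation}\label{eq: constants}
\beta\le\Big(1-\frac\e2\Big)\Big(1-\frac1n\Big),\qquad
\frac\delta\tau\le\Big(1-\frac\e2\Big)\Big(1-\frac1n\Big)\lambda .
\end{equation}

\subsection{The recursion}
For $1\le j\le q$, define
$$
a_j=\sum_{|S|=j,\ e(S)\le k}\tau^{e(S)}\|g(S)\|^2 .
$$
Let $j<q$. Substitute \eqref{eq: one step} into this sum and group the terms by
$T=S\cup\{x\}$. Each pair $(T,x)$ with $x\in T$ occurs at most once. By \eqref{eq: e}, the
coefficient of $\hat u_x(T)^2$ is at most
$$
\begin{cases}
\beta\,\tau^{e(T)}&\text{if $e(T)\le k$ and $x$ is isolated in $T$},\\
(\delta/\tau)\,\tau^{e(T)}&\text{if $e(T)\le k$ and $x$ is crowded in $T$},\\
\delta\,\tau^{k}&\text{if $e(T)>k$}.
\end{cases}
$$
Indeed, the last case can occur only when $e(S)=k$ and $x$ is crowded. For the sets with
$e(T)\le k$, apply \eqref{eq: constants} and Lemma~\ref{lem: Gram} with
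$c_x=\hat u_x(T)$. Since $\delta\le1$, the result is
$$
a_j\le\Big(1-\frac\e2\Big)a_{j+1}+\tau^k\sum_{|T|=j+1}\|\hat u(T)\|^2 .
$$
The Cauchy-Schwarz inequality and \eqref{eq: Parseval} give $a_q\le q$. Iterating, and
using \eqref{eq: Parseval} again, we find
$$
a_1\le q\Big(1-\frac\e2\Big)^{q-1}+\tau^k\le2e^{-6n}.
$$

By \eqref{eq: shift} with $S=\emptyset$, we have
$a_1=\sum_x\hat u_x(\{x\})^2=\sigma^{-1}\|\E u\|^2$. As $\sigma\le1$, it follows that
$\E\Pi_{yy}=\E u_y\le\sqrt2\,e^{-3n}$. The trace of $\Pi$ is the nullity of $A$, so
$$
\Prob\{A\text{ is dependent}\}\le\sum_{y\in Q}\E\Pi_{yy}\le\sqrt2\,Ne^{-3n}\le N^{-2}.
$$
This completes the proof of Theorem~\ref{thm: high}. \qed

\section{Low degrees: Proof of Theorem~\ref{thm: low}}\label{s: low}

Independence in this range is known \cite{ASW}, but Theorem~\ref{thm: count} needs the
stronger bound on the closure. As in \cite{BHL,BHSS}, we study the bias of a random
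polynomial. All ranks in this section are binary.

\subsection{Reductions}
Let $f$ be a uniformly random polynomial of degree at most $d$ over $\F_2$, and let
$b=N^{-1}\sum_x(-1)^{f(x)}$. For independent uniform points $x^1,\dots,x^w$, orthogonality
of characters gives
\begin{equation}\label{eq: bias}
\E b^w=\Prob\{\bar\x^1+\dots+\bar\x^w=0\}.
\end{equation}
In particular $\E b^2=1/N$. Let $\pi$ be the probability that a new uniform point lies in
the closure of $m$ independent uniform points. A union bound over the subsets of these $m$
points gives $\pi\le\E\,b(1+b)^m$.

The law of $b$ is symmetric, and $|(1+b)^m-1|\le3m|b|$ when $|b|\le1/p$. So the event
$|b|\le1/p$ contributes at most $3m\E b^2$. On its complement use Markov's inequality. For
every even $w$,
\begin{equation}\label{eq: pi}
\pi\le\frac{3m}N+2^mp^w\E b^w .
\end{equation}
Choose $w=2\lceil p/\sqrt n\rceil$ and $t=\lceil n^{2/3}\rceil$. Since $p\le(n+1)^d$ and
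$d\le n^{1/4}$, we have $p^w=2^{o(p)}$.

\subsection{Revealing the coordinates}
For $t\le j<n$, let $r_j$ be the rank, in degree $d-1$, of the projections of
$x^1,\dots,x^w$ onto the first $j$ coordinates. Call $j$ \emph{good} if
$r_j\ge\binom{j-t}{\le d-1}$.

To see that $j$ is usually good, reveal the projected points one at a time. While their
rank is below $\binom{j-t}{\le d-1}$, their closure has fewer than $2^{j-t}$ points by
Lemma~\ref{lem: Wei}. The next point then fails to raise the rank with probability at most
$2^{-t}$. By Lemma~\ref{lem: decay}, $\binom{j-t}{\le d-1}\le p_1\le dp/n\le w/2$. So if
$j$ is not good, at least $w/2$ such failures occur. The probability that some $j$ is not
good is therefore at most $n2^w2^{-tw/2}\le2^{-p}$.

Now reveal the coordinates one at a time, for all $w$ points together. The event in
\eqref{eq: bias} consists of one equation for each monomial. Given the first $j$
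coordinates, the monomials whose last variable has index $j+1$ impose a linear system of
rank $r_j$ on the $w$ new bits. It holds with probability $2^{-r_j}$. Moreover,
$$
\sum_{j=t}^{n-1}\binom{j-t}{\le d-1}=\binom{n-t}{\le d}-1\ge p-tp_1-1=(1-o(1))p .
$$
Thus $\E b^w\le2^{-(1-o(1))p}+2^{-p}$. Since $m\le(1-\e)p$, the last term of
\eqref{eq: pi} is at most $2^{-\e p/2}$. The expected size of the closure is $N\pi$, and
the theorem follows. \qed

\section{Spanning sets: Proof of Theorem~\ref{thm: span}}\label{s: span}

\subsection{Reductions}
Suppose that a set has real corank $r$, and add independent uniform points to it until it
spans. If the current corank lies in $(p_{l+1},p_l]$, then by \eqref{eq: small corank} more
than $2^{n-l-1}$ points lie outside the closure. The expected wait for the corank to drop
is then at most $2^{l+1}$. So the expected total number of added points is at most
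\begin{equation}\label{eq: wait}
W(r)=\sum_{0\le l\le d:\ p_{l+1}<r}2^{l+1}\min(r,p_l).
\end{equation}

We will exhibit a random set that is uniform given its size and that, with probability
$1-o(1)$, has at most $(1+3\e)p$ points and corank $r$ with $W(r)=o(p)$. By Markov's
inequality it then spans, with probability $1-o(1)$, after $\lfloor\e p\rfloor$ more points
are added. The enlarged set is again uniform given its size, so the theorem follows by
monotonicity. Passing to subsequences, we may assume that $\gamma=1/2-d/n$ either stays
above a positive constant or tends to zero.

\subsection{The case where \texorpdfstring{$\gamma$}{gamma} is bounded below}
Take a uniformly random set of $p$ points. The independence half of
Theorem~\ref{thm: rank} for $d\le n/2$ was derived from Theorems~\ref{thm: high}
and~\ref{thm: low} alone. It shows that $r/p\to0$ in probability. By
Lemma~\ref{lem: decay}, $2^lp_l/p\le e^{-2\gamma l}$. Dominated convergence in
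\eqref{eq: wait} gives $W(r)/p\to0$ in probability.

\subsection{The case where \texorpdfstring{$\gamma\to0$}{gamma tends to zero}}
Take $A_\theta$ with $\theta=(1+\e)^2R$. It has at most $(1+3\e)p$ points with probability
$1-o(1)$. By \eqref{eq: kappa}, $\kappa\to\infty$. By Lemma~\ref{lem: location}, the
expected number of points outside the binary closure is at most
$N\e^{-1}(1+\e)^{-\kappa}$. Put $l_0=\lfloor\e\kappa/2\rfloor$. With probability $1-o(1)$
this number of points is at most $2^{n-l_0}$. Then $r\le p_{l_0}$, by
\eqref{eq: small corank} and \eqref{eq: fields}. Lemma~\ref{lem: decay} yields
$$
\frac{W(r)}p\le2\sum_{l_0\le l\le d}\exp\Big(-2\gamma l-\frac{l(l-1)}{2n}\Big).
$$
Let $c>0$ denote constants that depend only on $\e$. If $\gamma^{-2}\le n/\log n$, then
$l_0\ge c\gamma^{-2}$ by \eqref{eq: kappa}, and the sum is $O(\gamma^{-1}e^{-c/\gamma})$.
Otherwise $l_0\ge cn/\log n$, and the sum is at most $n\exp(-cn/\log^2n)$. Both bounds tend
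to zero. \qed

\appendix
\section{Elementary bounds on binomial sums}

Let $1\le d\le n/2$, $\alpha=d/n$ and $\gamma=1/2-\alpha$. Recall that
$p_l=\binom{n-l}{\le d-l}$, so that $R(n-l,d-l)/R(n,d)=2^lp_l/p$.

\begin{lemma}[Decay]\label{lem: decay}
We have $p/(n+1)\le p_1\le dp/n$. For $0\le l\le d$,
$$
n^{-l}\le\frac{2^lp_l}p\le\exp\Big(-2\gamma l-\frac{l(l-1)}{2n}\Big).
$$
\end{lemma}

\begin{proof}
Double counting gives $np_1=\sum_{|I|\le d}|I|$, which lies between $p-1$ and $dp$. This
proves the first claim. Applied to the pair $(n-i,d-i)$, it gives
$$
\frac1n\le\frac{2p_{i+1}}{p_i}\le\frac{2(d-i)}{n-i}
=1-\frac{2\gamma n+i}{n-i}\le e^{-2\gamma-i/n}.
$$
Multiply these inequalities over $0\le i<l$.
\end{proof}

\begin{lemma}[Size of $R$]\label{lem: rate}
We have $\alpha^{-d}(1-\alpha)^{d-n}\le(n+1)p$ and
$$
\frac{e^{-4\gamma^2n}}{n+1}\le R\le e^{-2\gamma^2n}.
$$
\end{lemma}

\begin{proof}
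The most likely value of $\Bin(n,\alpha)$ is $d$, so its probability is at least
$1/(n+1)$. This gives the first claim. Hence
$(n+1)R\ge(1-2\gamma)^{-d}(1+2\gamma)^{d-n}\ge e^{-2\gamma(n-2d)}=e^{-4\gamma^2n}$.
The upper bound on $R$ is Hoeffding's inequality.
\end{proof}

\begin{lemma}[Stability]\label{lem: stability}
If $\gamma\le1/\log^2n$ and $l=O(\log n)$, then $2^lp_l/p\to1$.
\end{lemma}

\begin{proof}
Pascal's rule gives $p=2p_1+\binom{n-1}d$. Suppose that $\gamma=O(1/\log^2n)$. For
$d-\log^2n\le j\le d$, we have $\binom n{j-1}/\binom nj=1-O(1/\log^2n)$. So $p$ is at least
a constant multiple of $\binom nd\log^2n$, and $2p_1/p=1-O(1/\log^2n)$. The same estimate
applies to each pair $(n-i,d-i)$ with $i<l$. Multiplying gives $2^lp_l/p=1-O(1/\log n)$.
\end{proof}

\end{document}
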